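\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\rz}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\bp}{\mathbf p}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\polylog}{polylog}

\title{\bf\large Computing weighted smoothing splines in nearly linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Given data $(t_i,y_i)$, $i=1,\ldots,n$, with $t_i\in\rz^d$, a weighted smoothing spline minimizes a weighted sum of squared residuals plus a measure of roughness. For $d=1$ it can be computed in $O(n)$ operations. For $d\ge2$ the linear system is dense, and the known proofs of nearly linear cost require evenly spread sites. We show that in every fixed dimension thin plate splines of any order and Mat\'ern kriging predictors can be computed in nearly linear time for arbitrary sites and weights. The accuracy, the spread of the sites and the smallest weight enter only through their logarithms. The same holds when the squared residuals are replaced by arbitrary convex losses and the fitted values are confined to intervals. This covers robust, quantile and penalized likelihood splines and support vector machines. The proof compares the spline problem with a problem on a tree in which each observation is split among a few leaves.\\[1ex]
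{\em AMS Subject classifications:} Primary 65D10, secondary 62G08, 65F08, 68Q25, 90C25\\
{\bf Keywords:} thin plate splines, kriging, preconditioning, robust smoothing, image analysis
\end{abstract}

\section{Introduction}
\subsection{Weighted splines in one and more dimensions}
Suppose that values $y_1,\ldots,y_n$ have been observed at distinct sites $t_1,\ldots,t_n\in\rz^d$. The weighted smoothing spline $f_n$ solves
\begin{equation}\label{wss}
\min_g\ \sum_{i=1}^n\lambda_i\,(y_i-g(t_i))^2+R(g),
\end{equation}
where $R$ is a quadratic measure of roughness. Davies and Meise (2008) obtain locally adaptive fits by raising the $\lambda_i$ wherever the residuals fail a multiscale test. They must therefore solve (\ref{wss}) many times, with very unequal weights. For $d=1$ this is cheap because the equations can be put in banded form (Reinsch, 1967). For images they identify the cost of (\ref{wss}) as the chief obstacle to their method. They also formulate a version with absolute residuals, but set it aside in favour of cleaning the data first.

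The obstacle is as old as the thin plate spline (Duchon, 1977; Wahba, 1990). For $d\ge2$ the equations are dense and ill-conditioned, and elimination takes of the order of $n^3$ operations. Most practical methods change the problem, as do those of Vecchia (1988), Wood (2003) and Lindgren et al.~(2011). Others iterate, as do those of Dyn et al.~(1986), Sibson and Stone (1991), Beatson et al.~(2000) and Faul et al.~(2005). These often work well, but we know of no bound on their number of iterations which gives nearly linear cost for general sites.

In this paper we prove that (\ref{wss}) can be solved to accuracy $\eps$ in
\begin{equation}\label{cost}
n\,\polylog(\Delta W/\eps)
\end{equation}
operations (Theorem \ref{thlin}). Here $\Delta$ is essentially the ratio of the largest to the smallest distance between sites, and $1/W$ is a lower bound for the weights. The sites may form clusters, lie along curves or leave holes. The weights may be infinite, so interpolation is included. If the inputs have $O(\log n)$ digits and $\eps$ is a power of $1/n$, then (\ref{cost}) is $n\polylog n$. We prove the same bound for arbitrary convex losses with interval constraints (Theorem \ref{thconv}), and for simulating a Mat\'ern field at arbitrary sites (Theorem \ref{thsim}).

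The closest rigorous results known to us are the following. Sch\"afer, Sullivan and Owhadi (2021) and Sch\"afer, Katzfuss and Owhadi (2021) factorize kernel matrices in nearly linear time. Their guarantees concern Green's functions of elliptic boundary value problems and depend on how evenly the sites fill the domain. Angleitner et al.~(2023) show that inverse interpolation matrices have accurate hierarchical approximations, which is a statement about existence. Fefferman et al.~(2016) allow arbitrary sites and find an interpolant whose Sobolev norm is minimal up to a constant factor. They need an integrability exponent larger than $d$, which excludes quadratic roughness when $d\ge2$. Chen et al.~(2021) treat one-sided constraints in nearly linear time when the quadratic form is a graph Laplacian, which the thin plate energy is not.

\subsection{Contents}
Section 2 fixes the problem and collects standard facts. Section 3 constructs the tree and describes the procedure for (\ref{wss}), and Section 4 extends the procedure to convex losses. Section 5 gives examples and says what is not covered. The theorems and their proofs are in Section 6.

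\section{Splines and kernels}
\subsection{The measures of roughness}
We fix $d$ and a smoothness $s>d/2$, and put $m=\lceil s\rceil$. The letters $c$ and $C$ denote positive constants depending only on $d$ and $s$, and $\polylog(x)$ denotes a quantity bounded by $C(\log x)^C$. The Euclidean norm is $|\cdot|$. Throughout, $n\ge2$, $W\ge2$ and $0<\eps<1$. There are two cases.

In the {\em thin plate case} $s=m$ is an integer and
\[
R(g)=\sum_{|\beta|=m}\frac{m!}{\beta!}\int_{\rz^d}(D^\beta g)^2 .
\]
The null space $\cP$ consists of the polynomials of degree less than $m$. The kernel $\phi$ is a multiple of $|x|^{2m-d}$ for odd $d$ and of $|x|^{2m-d}\log|x|$ for even $d$. Rescaling only multiplies $R$ by a constant, so we assume that the set of sites has diameter 1.

In the {\em Mat\'ern case} $s$ is real and
\[
R(g)=\int_{\rz^d}(1+|\xi|^2)^s\,|\hat g(\xi)|^2\,d\xi .
\]
Now $\cP=\{0\}$ and $\phi$ is the Mat\'ern covariance of smoothness $s-d/2$. The solution of (\ref{wss}) is the kriging predictor for error variances $1/\lambda_i$.

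In both cases $H$ denotes the space of continuous functions with $R(g)<\infty$. We put
\[
q=\min\Big\{1,\ \min_{i\ne j}|t_i-t_j|\Big\},\qquad
\Delta=q^{-1}\max\Big\{2,\ \max_{i,j}|t_i-t_j|\Big\}.
\]
Comparing volumes gives $\log n\le C\log\Delta$.

Let $K_{ij}=\phi(t_i-t_j)$, and let $\cN$ be the space of $\alpha\in\rz^n$ with $\sum_i\alpha_ip(t_i)=0$ for all $p\in\cP$. For $\alpha\in\cN$ the function $g_\alpha=\sum_i\alpha_i\phi(\cdot-t_i)$ belongs to $H$, and the bilinear form of $R$ satisfies
\begin{equation}\label{repr}
R(g_\alpha,h)=\sum_i\alpha_ih(t_i),\qquad h\in H
\end{equation}
(Duchon, 1977; Wendland, 2005, Chapter 10). In particular $R(g_\alpha)=\alpha^tK\alpha$.

Placing a smooth bump of height $z_i$ and radius $q/2$ at each site gives an interpolant of $z\in\rz^n$ with roughness at most $|z|^2/\mu$, where $\mu=cq^{2s-d}\le1$. Write $z^t\Omega z$ for the least roughness of an interpolant of $z$. Taking $z=\alpha$ in this construction and applying Cauchy--Schwarz to (\ref{repr}) gives the second of the inequalities
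\begin{equation}\label{mu}
z^t\Omega z\le|z|^2/\mu,\qquad \alpha^tK\alpha\ge\mu|\alpha|^2\quad(\alpha\in\cN).
\end{equation}

We allow $0<\lambda_i\le\infty$, where an infinite weight means that $g(t_i)=y_i$ is required. Put $G=K+\mathrm{diag}(1/\lambda_i)$. Let $G^-$ be the inverse of the compression of $G$ to $\cN$, extended by zero on $\cN^\perp$. By (\ref{repr}) a solution of (\ref{wss}) is
\begin{equation}\label{sol}
f_n=g_{\alpha^*}+p^*,\qquad \alpha^*=G^-y,\qquad (p^*(t_i))_i=y-G\alpha^*,
\end{equation}
with $p^*\in\cP$, and the minimum value is $V(y)=y^tG^-y$. Two solutions differ by a polynomial in $\cP$ which vanishes at all sites. If all the weights are infinite then $G^-=\Omega$.

\subsection{Multiplying by the kernel matrix}
We count exact arithmetic operations, comparisons, integer parts, and evaluations of elementary functions, of $\phi$ and of the losses of Section 4. The following lemma is the well-known fast multipole method (Greengard and Rokhlin, 1987; Beatson and Newsam, 1992) in its interpolation form (Hackbusch, 2015).

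\begin{lemma}\label{fmm}
For $0<\eta<1$ there is a symmetric matrix $\hat K$ with $\Vert\hat K-K\Vert\le\eta\mu$ which can be applied to a vector in $n\polylog(\Delta/\eta)$ operations.
\end{lemma}
{\bf Proof.} Subdivide a cube containing the sites dyadically. Assign each pair $i\ne j$ to the first level at which the cubes of $t_i$ and $t_j$ do not touch. There are $O(\log\Delta)$ levels, and at each level an occupied cube is paired with at most $6^d$ others. For such a pair of cubes of side $r$, the function $\phi(x-x')$ is analytic and bounded by $C$ in a complex $cr$-neighbourhood of their product. Tensor Chebyshev interpolation of degree $O(\log(\Delta/\eta))$ in $(x,x')$ therefore has error at most $\eta\mu/n$, and it has rank $\polylog(\Delta/\eta)$. Use these interpolants off the diagonal and $\phi(0)$ on it.\hfill$\Box$

\medskip
It remains to find a preconditioner which is good for all sites and all weights.

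\section{Choosing the preconditioner}
\subsection{An overlapping tree}\label{tree}
Let $L\ge2$ be the smallest integer with $2^L>4\sqrt d/q$, and put
\[
b=d\,2^dL,\qquad r_\ell=b^{1-\ell}.
\]
Fix a non-decreasing piecewise polynomial $\chi\in C^m(\rz)$ which is 0 on $(-\infty,0]$ and 1 on $[1,\infty)$. For a level $\ell\in\{1,\ldots,L\}$, a shift $u_\ell\in\{0,\ldots,b-1\}$ and $k\in\mathbb Z^d$ define
\[
\theta_{\ell,k}(x)=\prod_{j=1}^d\Big\{\chi\Big(\frac{x^{(j)}}{r_{\ell+1}}-u_\ell-bk^{(j)}\Big)-\chi\Big(\frac{x^{(j)}}{r_{\ell+1}}-u_\ell-bk^{(j)}-b\Big)\Big\},
\]
where superscripts denote coordinates. For each $\ell$ these functions form a partition of unity. The support of $\theta_{\ell,k}$ lies in a closed cube $Q_{\ell,k}$ of side $r_\ell+r_{\ell+1}$, and adjacent cubes overlap in a strip of width $r_{\ell+1}$. No point lies in more than $2^d$ cubes of one level. There is a constant $C_0\ge1$ such that
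\begin{equation}\label{dtheta}
\sum_{|\beta|=j}|D^\beta\theta_{\ell,k}|\le C_0\,r_{\ell+1}^{-j},\qquad 1\le j\le m.
\end{equation}

A {\em node} of level $\ell$ is a sequence $\nu=(k_1,\ldots,k_\ell)$ for which
\[
\Theta_\nu=\theta_{1,k_1}\theta_{2,k_2}\cdots\theta_{\ell,k_\ell}
\]
is positive at some site. Its parent $\nu^-$ is obtained by deleting $k_\ell$. The root is the empty sequence, with $\Theta_\emptyset=1$. We write $Q_\nu=Q_{\ell,k_\ell}$ and denote the centre of this cube by $x_\nu$. Different nodes may have the same cube. The shifts are chosen in turn for $\ell=1,\ldots,L$, each so as to minimize the number of pairs $(i,\nu)$ with $\nu$ of level $\ell$ and $\Theta_\nu(t_i)>0$.

The leaves are the nodes of level $L$. The cube of a leaf has diameter less than $q$, so it contains exactly one site $t_{i(\nu)}$. We put $w_\nu=\Theta_\nu(t_{i(\nu)})$. Then
\begin{equation}\label{sumw}
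\sum_{\nu:\,i(\nu)=i}w_\nu=1,\qquad i=1,\ldots,n.
\end{equation}

A {\em tree function} $\bp=(p_\nu)$ assigns a polynomial of degree less than $m$ to every node, with $p_\emptyset\in\cP$. Its leaf values and their averages are
\[
v_\nu(\bp)=p_\nu(t_{i(\nu)}),\qquad \bar v_i(\bp)=\sum_{\nu:\,i(\nu)=i}w_\nu v_\nu(\bp).
\]
For $\nu$ of level $\ell\ge1$, let $\Vert p\Vert_\nu$ be the Euclidean norm of the coefficients of $p$ in the monomials $((x-x_\nu)/r_\ell)^\beta$. This norm is equivalent to $\sup_{Q_\nu}|p|$, with constants depending only on $d$ and $s$. We define the roughness of a tree function by
\begin{equation}\label{T}
T(\bp)=\sum_{\ell=1}^L r_\ell^{d-2s}\sum_{\nu\text{ of level }\ell}a_\nu\,\Vert p_\nu-p_{\nu^-}\Vert_\nu^2,
\end{equation}
where
\begin{equation}\label{a}
a_\nu=\prod_{j=1}^{\ell-1}\Big(\theta_{j,k_j}(x_\nu)+C_0\,\frac{r_\ell}{r_{j+1}}\Big).
\end{equation}

Theorem \ref{thtree} shows that the tree has at most $3n$ nodes on each level. It also shows that one can pass between functions and tree functions in either direction while increasing the roughness by at most a factor
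\[
\kappa=Cb^{2s+1}=O\big((\log\Delta)^{2s+1}\big).
\]
In one direction the value at a site is copied to its leaves. In the other the leaf values are averaged. Neither operation increases a convex loss attached to the site, provided that the loss is shared among the leaves in the proportions $w_\nu$. This is why one tree serves for all weights and all losses.

Several ingredients have appeared before. Irving et al.~(1997) introduced overlapping trees, with copied observations and averaged estimates, as approximate models for random fields. Shifting a grid to keep points away from its boundaries goes back to Hochbaum and Maass (1985). The estimates are of the kind used for multilevel preconditioners (Bramble et al., 1990), and comparison through a larger space is the fictitious space method of Nepomnyaschikh (1991). What is new is a tree whose overlaps are thin enough to keep its size nearly linear, and yet wide enough to keep $\kappa$ polylogarithmic, for every set of sites.

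\subsection{The procedure}\label{proc}
The tree version of (\ref{wss}) is
\begin{equation}\label{VT}
V_T(y)=\min_{\bp}\Big\{\sum_{\text{leaves }\nu}w_\nu\lambda_{i(\nu)}\big(y_{i(\nu)}-v_\nu(\bp)\big)^2+T(\bp)\Big\}.
\end{equation}
This is a quadratic form, say $V_T(y)=y^tMy$ with $M$ symmetric. It is evaluated by eliminating the polynomials from the leaves upwards, as in the Kalman filter on a tree (Chou et al., 1994).

For a leaf $\nu$ with site $t_i$, minimizing over $p_\nu$ leaves the term $\omega_\nu(y_i-p_{\nu^-}(t_i))^2$, where
\[
\omega_\nu^{-1}=(w_\nu\lambda_i)^{-1}+\max\big\{p(t_i)^2:\ a_\nu r_L^{d-2s}\Vert p\Vert_\nu^2\le1\big\}.
\]
This is also valid for $\lambda_i=\infty$. Eliminating any other node leaves a convex quadratic function of the boundedly many coefficients of its parent. After minimizing at the root, a downward pass gives a minimizer $\bp$. Differentiating with respect to $y_i$ gives
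\[
(My)_i=\sum_{\nu:\,i(\nu)=i}\omega_\nu\big(y_i-p_{\nu^-}(t_i)\big).
\]
Thus $M$ is applied with $O(1)$ operations per node.

The procedure is as follows. Put $\hat G=\hat K+\mathrm{diag}(1/\lambda_i)$ and run the conjugate gradient method for $\hat G$ on $\cN$, with right-hand side $y$, preconditioner $M$ and starting value 0. If $\alpha$ is the last iterate, let $p\in\cP$ be an ordinary least squares fit to the vector $y-\hat G\alpha$. Return $g=g_\alpha+p$.

\section{Robustness and constraints}\label{robust}
Let $I_1,\ldots,I_n\subset[-W,W]$ be closed intervals of length at least $1/W$. Let $\psi_i$ be a convex function on $I_i$ with Lipschitz constant at most $W$. We only need to be able to evaluate the $\psi_i$. The problem is
\[
\min_g\ \sum_{i=1}^n\psi_i(g(t_i))+R(g)\quad\text{subject to}\quad g(t_i)\in I_i,\ i=1,\ldots,n.
\]
In terms of the fitted values it reads
\begin{equation}\label{F}
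\min\ F(z)=\sum_{i=1}^n\psi_i(z_i)+z^t\Omega z,\qquad z\in I_1\times\cdots\times I_n.
\end{equation}

We start at any feasible $z$ and repeat the following step. Compute an approximation $\alpha$ to $\Omega z$ by the procedure of Section \ref{proc} with infinite weights, and put
\[
\rho_i(v)=2\alpha_iv+\psi_i(z_i+v)-\psi_i(z_i),\qquad v\in I_i-z_i.
\]
Find a tree function which makes
\begin{equation}\label{Phi}
\Phi(\bp)=\sum_{\text{leaves }\nu}w_\nu\,\rho_{i(\nu)}(v_\nu(\bp))+\kappa T(\bp)
\end{equation}
roughly minimal, and replace $z$ by $z+\bar v(\bp)$. We shall see that a rough minimizer can be found by one linear program of small treewidth, and that each step removes about a fraction $1/(2\kappa^2)$ of the remaining error.

The losses are neither smoothed nor replaced by quadratics, so the number of steps does not depend on their curvature. Combining partitions of unity with convexity in order to respect constraints is due to Tai (2003). Refinement by rough solutions of tree-like problems is the scheme which Chen et al.~(2021) use for graph Laplacians.

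\section{Image analysis and other examples}
\subsection{Weighted thin plate splines}
For an image with $n$ pixels we have $d=s=2$ and $\Delta\le C\sqrt n$. The tree depends only on the sites and is built once. In the method of Davies and Meise (2008) the weights never fall below their common starting value, so one value of $W$ serves throughout. Each of their spline fits then costs $n\polylog(nW/\eps)$ operations, however unequal the weights have become. This remains true if arbitrary pixels are missing.

\subsection{Other losses}
The choice $\psi_i(z)=\lambda_i|y_i-z|$ gives their robust spline, in any dimension. Comparison with $g=0$ shows that its residuals are bounded by $\sum_j\lambda_j|y_j|/\min_j\lambda_j$, so the intervals can be chosen to have no effect. Quantile losses and Huber's loss are treated in the same way.

The Poisson negative log-likelihood on a compact range gives penalized likelihood estimates for photon counts. The logistic and hinge losses give kernel logistic regression and support vector machines. With $\psi_i=0$ and $I_i=[y_i-c_i,y_i+c_i]$ we obtain the smoothest function within prescribed tolerances of the data.

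\subsection{Limitations}
Each loss and each constraint in (\ref{F}) involves a single site. Constraints on sums of residuals over many sites, as in Davies et al.~(2009) and Grasmair et al.~(2018), are not covered. Nor do we bound the number of times the method of Davies and Meise updates its weights. The powers of the logarithm grow with $d$ and $s$ and have not been optimized. The operation counts are for exact arithmetic, and we make no claim about rounding errors or about speed in practice.

\section{Running times}
\subsection{Comparing the two measures of roughness}
\begin{theorem}\label{thtree}
The tree of Section \ref{tree} has the following properties, with $\kappa=Cb^{2s+1}\ge1$.
\begin{itemize}
\item[(a)] It has at most $3n$ nodes on each level. The tree and the numbers $a_\nu$ and $w_\nu$ can be computed in $n\polylog(\Delta)$ operations.
\item[(b)] For every tree function $\bp$ there is a $g\in H$ with $g(t_i)=\bar v_i(\bp)$ for all $i$ and $R(g)\le\kappa T(\bp)$.
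\item[(c)] For every $g\in H$ there is a tree function $\bp$ with $v_\nu(\bp)=g(t_{i(\nu)})$ for all leaves $\nu$ and $T(\bp)\le\kappa R(g)$.
\end{itemize}
\end{theorem}
{\bf Proof.} (a) Let $N_\ell(x)$ be the number of $k$ with $\theta_{\ell,k}(x)>0$. The number of pairs $(i,\nu)$ with $\nu$ of level $\ell$ and $\Theta_\nu(t_i)>0$ is
\[
\sum_{i=1}^n\prod_{j\le\ell}N_j(t_i).
\]
We always have $N_\ell(x)\le2^d$. Moreover $N_\ell(x)=1$ unless $\lfloor x^{(j)}/r_{\ell+1}\rfloor\equiv u_\ell\pmod b$ for some coordinate $j$, which happens for at most $d$ of the $b$ shifts. The average of $N_\ell(x)$ over the shifts is therefore at most $1+d2^d/b=1+1/L$.

The best shift thus multiplies the number of pairs by at most $1+1/L$. This number never exceeds $n(1+1/L)^L\le3n$, and it bounds the number of nodes on the level. Trying all shifts, sorting the pairs and evaluating (\ref{a}) takes $n\polylog(\Delta)$ operations.

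\medskip
For (b) and (c) we need two estimates. The first is that for each $\ell\ge1$ and each $k$,
\begin{equation}\label{suma}
\sum_{\nu\text{ of level }\ell:\ k_\ell=k}a_\nu\le C .
\end{equation}
All nodes in this sum have the same centre $x_\nu$. For each of them and each $j<\ell$ the cubes $Q_{j,k_j}$ and $Q_{\ell,k}$ share a site, which leaves at most $3^d$ possible values of $k_j$. As $\sum_{k'}\theta_{j,k'}(x_\nu)=1$, the sum is at most
\[
\prod_{j<\ell}\big(1+3^dC_0\,b^{j+1-\ell}\big)\le\exp(2\cdot3^dC_0).
\]

The second estimate is that for $\nu$ of level $\ell$,
\begin{equation}\label{dTheta}
|D^\beta\Theta_\nu|\le C a_\nu\,(b/r_\ell)^{|\beta|},\qquad|\beta|\le m.
\end{equation}
It suffices to consider $x\in Q_\nu$, where $|x-x_\nu|_\infty\le r_\ell$. Let $A_j$ be the $j$th factor in (\ref{a}). By (\ref{dtheta}) and the mean value theorem, $\theta_{j,k_j}(x)\le A_j$. For $1\le|\beta|\le m$ we have $r_\ell\le r_{j+1}$ and hence
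\[
|D^\beta\theta_{j,k_j}(x)|\le C_0\Big(\frac{r_\ell}{r_{j+1}}\Big)^{|\beta|}r_\ell^{-|\beta|}\le A_j\,r_\ell^{-|\beta|}.
\]
The last factor of $\Theta_\nu$ satisfies $|D^\beta\theta_{\ell,k_\ell}|\le C_0(b/r_\ell)^{|\beta|}$. Leibniz' rule now bounds $|D^\beta\Theta_\nu|$ by $C_0a_\nu((\ell-1+b)/r_\ell)^{|\beta|}$. Since $\ell\le b$, this proves (\ref{dTheta}).

\medskip
(b) Put
\[
g=p_\emptyset+\sum_{\ell=1}^Lg_\ell,\qquad g_\ell=\sum_{\nu\text{ of level }\ell}\Theta_\nu\,(p_\nu-p_{\nu^-}).
\]
Every sequence $\nu$ with $\Theta_\nu(t_i)>0$ is a node. Hence at a site the $\Theta_\nu$ of the children of a node add up to that of the node. The sum over $\ell$ therefore telescopes, and $g(t_i)=\bar v_i(\bp)$.

On $Q_\nu$ a polynomial of degree less than $m$ satisfies $|D^\beta p|\le Cr_\ell^{-|\beta|}\Vert p\Vert_\nu$. Together with (\ref{dTheta}) this gives, for $|\beta|\le m$,
\[
|D^\beta g_\ell(x)|\le C(b/r_\ell)^{|\beta|}\sum_{\nu:\,x\in Q_\nu}a_\nu\Vert p_\nu-p_{\nu^-}\Vert_\nu ,
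\]
the sum being over level $\ell$. By (\ref{suma}) the $a_\nu$ in this sum add up to at most $C$. We apply Cauchy--Schwarz and integrate to obtain
\[
\int(D^\beta g_\ell)^2\le C(b/r_\ell)^{2|\beta|}\,r_\ell^d\sum_{\nu\text{ of level }\ell}a_\nu\Vert p_\nu-p_{\nu^-}\Vert_\nu^2 .
\]
Now $b/r_\ell\ge1$, and $\Vert g_\ell\Vert_{H^s}\le\Vert g_\ell\Vert_{L^2}^{1-s/m}\Vert g_\ell\Vert_{H^m}^{s/m}$ by H\"older's inequality for the Fourier transform. It follows that $R(g_\ell)$ is at most $Cb^{2s}$ times the $\ell$th term of (\ref{T}). Consequently
\[
R(g)\le L\sum_\ell R(g_\ell)\le Cb^{2s+1}T(\bp).
\]

(c) For a cube $Q$ let $|g|_{s,Q}$ be the Sobolev seminorm of order $s$ on $Q$, or the Slobodeckij seminorm if $s$ is not an integer. If $Q$ has side $r$, there is a polynomial $\pi$ of degree less than $m$ with
\begin{equation}\label{jackson}
\sup_Q|g-\pi|\le Cr^{s-d/2}|g|_{s,Q}.
\end{equation}
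For the unit cube this is the Bramble--Hilbert lemma (Dupont and Scott, 1980) combined with Sobolev's embedding, and the general case follows by scaling. For any family of cubes with bounded overlap, $\sum_Q|g|^2_{s,Q}\le CR(g)$.

Let $Q^*_{\ell,k}$ be the cube of side $3r_\ell$ concentric with $Q_{\ell,k}$, and let $\pi_{\ell,k}$ satisfy (\ref{jackson}) on it. If $\ell=L$ and $Q_{L,k}$ contains a site, add a constant to $\pi_{L,k}$ so that it agrees with $g$ at that site. This at most doubles the constant in (\ref{jackson}). Put $p_\nu=\pi_{\ell,k_\ell}$ for $\nu$ of level $\ell\ge1$. The leaf values are then as required.

For $\ell\ge2$ the cube $Q_\nu$ lies in both $Q^*_{\ell,k_\ell}$ and $Q^*_{\ell-1,k_{\ell-1}}$. Hence
\[
r_\ell^{d-2s}\Vert p_\nu-p_{\nu^-}\Vert_\nu^2\le C\Big(|g|^2_{s,Q^*_{\ell,k_\ell}}+b^{2s-d}\,|g|^2_{s,Q^*_{\ell-1,k_{\ell-1}}}\Big).
\]
We multiply by $a_\nu$ and sum over level $\ell$. By (\ref{suma}) the nodes with a given $k_\ell$ have total weight at most $C$. A cube of level $\ell-1$ meets at most $Cb^d$ cubes of level $\ell$, so the nodes with a given $k_{\ell-1}$ have total weight at most $Cb^d$. The $\ell$th term of (\ref{T}) is therefore at most $Cb^{2s}R(g)$.

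On level 1 we have $a_\nu=r_1=1$. In the thin plate case there are at most $C$ such nodes, and their cubes lie in the cube of side 6 centred at $t_1$. We choose $p_\emptyset$ by (\ref{jackson}) for that cube. In the Mat\'ern case $p_\emptyset=0$, and (\ref{jackson}) gives
\[
\Vert\pi_{1,k}\Vert_\nu\le C\big(\Vert g\Vert_{L^2(Q^*_{1,k})}+|g|_{s,Q^*_{1,k}}\big).
\]
In both cases the first term of (\ref{T}) is at most $CR(g)$. Summing over the $L\le b$ levels proves (c).\hfill$\Box$

\subsection{Weighted smoothing splines}
\begin{theorem}\label{thlin}
\quad
\begin{itemize}
\item[(a)] For all sites, all weights in $(0,\infty]$ and all $y$,
\[
\kappa^{-1}\,y^tG^-y\le y^tMy\le\kappa\,y^tG^-y .
\]
\item[(b)] Suppose that $1/W\le\lambda_i\le\infty$ for all $i$. In $n\polylog(\Delta W/\eps)$ operations the procedure of Section \ref{proc} returns $g=g_\alpha+p$ with
\[
\max_i|g(t_i)-f_n(t_i)|+R(g-f_n)^{1/2}+|\alpha-\alpha^*|\le\eps|y| .
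\]
It is deterministic and uses $O\big((\log\Delta)^{2s+1}\log(\Delta W/\eps)\big)$ iterations.
\end{itemize}
\end{theorem}
{\bf Proof.} (a) Given $\bp$, take $g$ from Theorem \ref{thtree}(b). By (\ref{sumw}) and Jensen's inequality,
\[
\lambda_i(y_i-g(t_i))^2\le\sum_{\nu:\,i(\nu)=i}w_\nu\lambda_i\big(y_i-v_\nu(\bp)\big)^2 .
\]
For $\lambda_i=\infty$ this says that $g(t_i)=y_i$ whenever all the leaf values equal $y_i$. As $R(g)\le\kappa T(\bp)$, we obtain $V(y)\le\kappa V_T(y)$.

Conversely, given $g$, take $\bp$ from Theorem \ref{thtree}(c). By (\ref{sumw}) the data terms of (\ref{wss}) and (\ref{VT}) are equal, so $V_T(y)\le\kappa V(y)$.

\medskip
(b) By (a) the matrix $M$ vanishes on $\cN^\perp$ and maps into $\cN$, so the iterates stay in $\cN$. Write $\Vert\alpha\Vert_G^2=\alpha^tG\alpha$ for $\alpha\in\cN$, and let $\eta\le1/2$. Lemma \ref{fmm} and (\ref{mu}) give
\begin{equation}\label{pert}
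|\alpha^t(\hat G-G)\alpha'|\le\eta\,\Vert\alpha\Vert_G\Vert\alpha'\Vert_G,\qquad\alpha,\alpha'\in\cN .
\end{equation}
Hence the eigenvalues of $M\hat G$ on $\cN$ lie in $[1/(2\kappa),2\kappa]$.

Let $\hat\alpha\in\cN$ solve $\hat G\hat\alpha-y\in\cN^\perp$, and put $\delta_0=\hat\alpha-\alpha^*$. Then $\delta_0^t\hat G\delta_0=\delta_0^t(G-\hat G)\alpha^*$, and (\ref{pert}) gives $\Vert\delta_0\Vert_G\le2\eta\Vert\alpha^*\Vert_G$. By the usual bound for conjugate gradients, $O(\kappa\log(1/\eta))$ iterations produce an $\alpha$ with $\Vert\alpha-\hat\alpha\Vert_G\le\eta\Vert\hat\alpha\Vert_G$. Also $\Vert\alpha^*\Vert_G^2=V(y)\le y^t\Omega y\le|y|^2/\mu$. For $\delta=\alpha-\alpha^*$ we therefore have
\[
R(g-f_n)^{1/2}\le\Vert\delta\Vert_G\le C\eta\mu^{-1/2}|y|,\qquad|\delta|\le C\eta\mu^{-1}|y| .
\]

Let $\Pi$ be the orthogonal projection onto $\cN^\perp$. By (\ref{sol}) and the choice of $p$, the vector of the differences $g(t_i)-f_n(t_i)$ is
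\[
K\delta-\Pi\big(G\delta+(\hat K-K)\alpha\big).
\]
Since $\Vert K\Vert\le Cn$, its norm is at most $(Cn+W)|\delta|+\eta\mu|\alpha|$. Here $|\alpha|\le C|y|/\mu$. The required accuracy is thus reached with $\eta=\eps(\Delta W)^{-C}$. Each iteration applies $M$ and $\hat G$ once, and the least squares fit takes $O(n)$ operations.\hfill$\Box$

\subsection{Convex losses}
We use the following result of Dong, Lee and Ye (2021, Theorem 1.1). Consider a linear program
\[
\min\ \gamma^tx\quad\text{subject to}\quad Ax=h,\quad l\le x\le u,
\]
with $N$ variables and $A$ of full row rank. Join two rows of $A$ by an edge if some column is non-zero in both, and suppose that a tree decomposition of this graph of width $\tau$ is given. Suppose also that some feasible point satisfies $l_j+r\le x_j\le u_j-r$ for all $j$. Then for $0<\delta\le1/2$ a randomized algorithm finds a feasible point whose cost exceeds the minimum by at most $\delta\,|\gamma|\,|u-l|$. Its expected number of operations is at most $N\tau^2$ times a fixed power of $\log(N|u-l|/(r\delta))$.

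\begin{theorem}\label{thconv}
Under the assumptions of Section \ref{robust}, let $z^*$ solve (\ref{F}). A randomized algorithm finds a feasible $z$ with
\[
F(z)\le F(z^*)+\eps,\qquad (z-z^*)^t\Omega(z-z^*)\le\eps,
\]
in an expected number of $n\polylog(\Delta W/\eps)$ operations.
\end{theorem}
The spline through $z$ is then obtained from Theorem \ref{thlin}.

\medskip\noindent
{\bf Proof.} The second inequality follows from the first, because $z^*$ is optimal and the $\psi_i$ are convex. Call a positive number {\em moderate} if its logarithm is at most $\polylog(\Delta W/\eps)$ in absolute value. Let $\eta\le1/W$ be a moderate number, to be fixed at the end. We analyse one step, starting from a feasible $z$ with $\Gamma=F(z)-F(z^*)$.

\medskip
{\em Step 1: the tree problem.} By Theorem \ref{thlin} we can arrange that $|\alpha-\Omega z|\le\eta$. Whenever $z+v$ is feasible we then have
\begin{equation}\label{expand}
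\Big|F(z+v)-F(z)-\sum_i\rho_i(v_i)-v^t\Omega v\Big|\le\eta_1:=4W\sqrt n\,\eta .
\end{equation}
Put $U=4W(\kappa nb^{L^2}/\mu)^{1/2}$, which is moderate. Call $\bp$ {\em admissible} if $v_\nu(\bp)\in I_{i(\nu)}-z_{i(\nu)}$ for every leaf, and if the coefficients of every $p_\nu-p_{\nu^-}$ in the basis of $\nu$ lie in $[-U,U]$. The admissible set is convex and contains 0.

If $\bp$ is admissible then $z+\bar v(\bp)$ is feasible. Jensen's inequality, Theorem \ref{thtree}(b) and (\ref{expand}) give
\begin{equation}\label{down}
F(z+\bar v(\bp))-F(z)\le\Phi(\bp)+\eta_1 .
\end{equation}

In the other direction put $v^*=z^*-z$ and apply Theorem \ref{thtree}(c) to the smoothest interpolant of $v^*$. This gives $\bp^*$ with leaf values $v^*_{i(\nu)}$ and
\[
T(\bp^*)\le\kappa\,v^{*t}\Omega v^*\le4\kappa nW^2/\mu .
\]
By (\ref{a}) all the weights $r_\ell^{d-2s}a_\nu$ in (\ref{T}) are at least $b^{-L^2}$, so $\bp^*$ is admissible. The $\rho_i$ are convex and vanish at 0, and $T$ is quadratic. Hence
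\begin{equation}\label{up}
\Phi(\kappa^{-2}\bp^*)\le\kappa^{-2}\Big(\sum_i\rho_i(v_i^*)+v^{*t}\Omega v^*\Big)\le-\kappa^{-2}(\Gamma-\eta_1).
\end{equation}

{\em Step 2: piecewise linear terms.} The function $\Phi$ is a sum of $N_0=O(nL)$ terms. Each is a convex function $\rho$ of one leaf value or of one coefficient of some $p_\nu-p_{\nu^-}$. Each $\rho$ vanishes at 0 and is considered on an interval $[e_-,e_+]\ni0$ of length between $1/W$ and $2U$. All the terms have Lipschitz constant at most some moderate $\Lambda$ which does not depend on $\eta$ or $z$.

Let $\tilde\rho$ interpolate $\rho$ linearly at $e_-$, at $e_+$, and at those points $\pm2^j\eta$, $j\ge0$, which lie in $[e_-+\eta,e_+-\eta]$. Then $\tilde\rho$ is convex, has Lipschitz constant at most $\Lambda$, and satisfies $\tilde\rho\ge\rho$. It has $O(\log(U/\eta))$ pieces, each of length at least $\eta$. We claim that
\begin{equation}\label{half}
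\tilde\rho(v/2)\le\rho(v)/2+5\Lambda\eta,\qquad v\in[e_-,e_+].
\end{equation}
The point 0, and every point $\pm2^j\eta$ in the interval, is within $2\eta$ of an interpolation point. At these points $\tilde\rho\le\rho+4\Lambda\eta$. This gives (\ref{half}) for $|v|<\eta$. For $v\ge\eta$ choose $\xi=2^j\eta\in[v/2,v]$. Convexity of $\tilde\rho$ and then of $\rho$ gives
\[
\tilde\rho(v/2)\le\frac v{2\xi}\,\tilde\rho(\xi)+\Big(1-\frac v{2\xi}\Big)\tilde\rho(0)\le\frac v{2\xi}\,\rho(\xi)+4\Lambda\eta\le\frac{\rho(v)}2+4\Lambda\eta .
\]
The case $v\le-\eta$ is the same.

Let $\tilde\Phi$ be the sum of the $\tilde\rho$. Then $\tilde\Phi\ge\Phi$, and by (\ref{up}) and (\ref{half}),
\begin{equation}\label{lpval}
\min_{\bp\text{ admissible}}\tilde\Phi(\bp)\le-\frac{\Gamma}{2\kappa^2}+\eta_1+5N_0\Lambda\eta .
\end{equation}

{\em Step 3: the linear program.} We take as variables the coefficients of the $p_\nu$, together with one variable for each piece of each $\tilde\rho$. A piece variable ranges from 0 to the length of its piece, and its cost is the slope of the piece. For each $\tilde\rho$ there is one equation, which says that its argument equals $e_-$ plus the sum of its piece variables. The slopes of each $\tilde\rho$ increase. Hence, up to a fixed additive constant, the cost is at least $\tilde\Phi(\bp)$, with equality when the pieces are filled from left to right. There are $N=O(N_0\log(U/\eta))$ variables. Each equation contains a variable which occurs in no other, so the matrix has full row rank.

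We must also supply bounds for the polynomial coefficients. Subtracting from all the $p_\nu$ a polynomial of $\cP$ which vanishes at every site changes neither the leaf values nor the differences. We may therefore restrict $p_\emptyset$ to a complement of these polynomials in $\cP$. At a feasible point the differences $p_\nu-p_\emptyset$ are bounded, and hence so are the values of $p_\emptyset$ at the sites. These values now determine $p_\emptyset$. All coefficients thus obey a bound which is easily computed. We rescale these variables, which have zero cost, so that they lie in $[-1/2,1/2]$ at every feasible point, and we give them the redundant bounds $\pm1$.

For an interior point take $p_\nu=0$ at all nodes other than leaves. At a leaf take the constant equal to the midpoint of $I_{i(\nu)}-z_{i(\nu)}$, which is at most $2W\le U/2$ in absolute value. The argument of every $\tilde\rho$ then lies in the middle half of its interval. Filling all the pieces of each $\tilde\rho$ to the same fraction gives a feasible point with $r=\eta/4$.

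Assign each equation to the node from which its term comes. A coefficient of $p_\nu$ occurs only in the equations of $\nu$ and of its children. Let these equations form the bag at $\nu$, except that in the Mat\'ern case the root has no variables and gets an empty bag. An equation of $\nu$ appears only in the bags at $\nu$ and $\nu^-$. This is therefore a tree decomposition, and its width is $O(b^d)$.

Finally, $|\gamma|$ and $|u-l|$ have moderate upper bounds. The theorem of Dong, Lee and Ye thus finds an admissible $\bp$ with $\tilde\Phi(\bp)\le\min\tilde\Phi+\eta$ in an expected number of $n\polylog(\Delta W/\eps)$ operations.

\medskip
{\em Step 4: iteration.} By (\ref{down}) and (\ref{lpval}) the error $\Gamma'$ after the step satisfies
\[
\Gamma'\le\Big(1-\frac1{2\kappa^2}\Big)\Gamma+2\eta_1+(5N_0\Lambda+1)\eta .
\]
Choose a moderate $\eta$ so small that the last two terms add up to at most $\eps/(4\kappa^2)$. After $j$ steps the error is at most $\Gamma_0\exp(-j/(2\kappa^2))+\eps/2$. By (\ref{mu}) the initial error satisfies $\Gamma_0\le3nW^2/\mu$. Hence $O(\kappa^2\log(\Delta W/\eps))$ steps suffice.\hfill$\Box$

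\subsection{Simulation}
The same tree yields a fast square root of the kernel matrix.

\begin{theorem}\label{thsim}
In the Mat\'ern case, $n\polylog(\Delta/\eps)$ operations and $O(n\log\Delta)$ standard Gaussian variables suffice to generate a centred Gaussian vector whose covariance $\Sigma$ satisfies $(1-\eps)K\preceq\Sigma\preceq(1+\eps)K$.
\end{theorem}
{\bf Proof.} Take all weights infinite. The minimizer in (\ref{VT}) is linear in $y$. Hence $V_T(y)=|Ey|^2$, where $Ey$ lists the weighted coefficients which are squared in (\ref{T}), and $M=E^tE$. The elimination of Section \ref{proc} computes $Ey$ by $O(nL)$ additions and multiplications by constants which do not depend on $y$. Reversing these operations applies $E^t$ at the same order of cost.

Take $\eta=\eps/3$ in Lemma \ref{fmm}. By Theorem \ref{thlin}(a) the spectrum of $B=\hat K^{1/2}M\hat K^{1/2}$ lies in $[1/(2\kappa),2\kappa]$. Truncating the binomial series of $x^{-1/2}$ about $2\kappa$ gives a polynomial $h$ of degree $O(\kappa^2\log(\kappa/\eps))$ with $|xh(x)^2-1|\le\eps/3$ on this interval. For a standard Gaussian vector $Z$, the vector
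\[
\hat KE^t\,h(E\hat KE^t)\,Z
\]
has covariance $\hat K^{1/2}Bh(B)^2\hat K^{1/2}$. This lies between $(1-\eps/3)^2K$ and $(1+\eps/3)^2K$.\hfill$\Box$

\section*{References}
\begin{small}
\begin{description}\it\normalfont
\item Angleitner, N., Faustmann, M. and Melenk, J.~M. (2023). $\mathcal H$-inverses for RBF interpolation. {\em Adv. Comput. Math.} 49.
\item Beatson, R.~K., Light, W.~A. and Billings, S. (2000). Fast solution of the radial basis function interpolation equations: domain decomposition methods. {\em SIAM J. Sci. Comput.} 22, 1717--1740.
\item Beatson, R.~K. and Newsam, G.~N. (1992). Fast evaluation of radial basis functions: I. {\em Comput. Math. Appl.} 24, 7--19.
\item Bramble, J.~H., Pasciak, J.~E. and Xu, J. (1990). Parallel multilevel preconditioners. {\em Math. Comp.} 55, 1--22.
\item Chen, L., Peng, R. and Wang, D. (2021). 2-norm flow diffusion in near-linear time. {\em Proc. 62nd IEEE Symposium on Foundations of Computer Science}.
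\item Chou, K.~C., Willsky, A.~S. and Benveniste, A. (1994). Multiscale recursive estimation, data fusion, and regularization. {\em IEEE Trans. Automat. Control} 39, 464--478.
\item Davies, P.~L., Kovac, A. and Meise, M. (2009). Nonparametric regression, confidence regions and regularization. {\em Ann. Statist.} 37, 2597--2625.
\item Davies, P.~L. and Meise, M. (2008). Approximating data with weighted smoothing splines. {\em J. Nonparametr. Stat.} 20, 207--228. arXiv:0712.1692.
\item Dong, S., Lee, Y.~T. and Ye, G. (2021). A nearly-linear time algorithm for linear programs with small treewidth: a multiscale representation of robust central path. {\em Proc. 53rd ACM Symposium on Theory of Computing}. arXiv:2011.05365.
\item Duchon, J. (1977). Splines minimizing rotation-invariant semi-norms in Sobolev spaces. In {\em Constructive Theory of Functions of Several Variables}, 85--100. Springer.
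\item Dupont, T. and Scott, R. (1980). Polynomial approximation of functions in Sobolev spaces. {\em Math. Comp.} 34, 441--463.
\item Dyn, N., Levin, D. and Rippa, S. (1986). Numerical procedures for surface fitting of scattered data by radial functions. {\em SIAM J. Sci. Statist. Comput.} 7, 639--659.
\item Faul, A.~C., Goodsell, G. and Powell, M.~J.~D. (2005). A Krylov subspace algorithm for multiquadric interpolation in many dimensions. {\em IMA J. Numer. Anal.} 25, 1--24.
\item Fefferman, C., Israel, A. and Luli, G.~K. (2016). Fitting a Sobolev function to data I--III. {\em Rev. Mat. Iberoam.} 32.
\item Grasmair, M., Li, H. and Munk, A. (2018). Variational multiscale nonparametric regression: smooth functions. {\em Ann. Inst. Henri Poincar\'e Probab. Stat.} 54, 1058--1097.
\item Greengard, L. and Rokhlin, V. (1987). A fast algorithm for particle simulations. {\em J. Comput. Phys.} 73, 325--348.
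\item Hackbusch, W. (2015). {\em Hierarchical Matrices: Algorithms and Analysis}. Springer.
\item Hochbaum, D.~S. and Maass, W. (1985). Approximation schemes for covering and packing problems in image processing and VLSI. {\em J. ACM} 32, 130--136.
\item Irving, W.~W., Fieguth, P.~W. and Willsky, A.~S. (1997). An overlapping tree approach to multiscale stochastic modeling and estimation. {\em IEEE Trans. Image Process.} 6, 1517--1529.
\item Lindgren, F., Rue, H. and Lindstr\"om, J. (2011). An explicit link between Gaussian fields and Gaussian Markov random fields. {\em J. R. Stat. Soc. B} 73, 423--498.
\item Nepomnyaschikh, S.~V. (1991). Mesh theorems on traces, normalizations of function traces and their inversion. {\em Soviet J. Numer. Anal. Math. Modelling} 6, 223--242.
\item Reinsch, C.~H. (1967). Smoothing by spline functions. {\em Numer. Math.} 10, 177--183.
\item Sch\"afer, F., Katzfuss, M. and Owhadi, H. (2021). Sparse Cholesky factorization by Kullback--Leibler minimization. {\em SIAM J. Sci. Comput.} 43, A2019--A2046.
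\item Sch\"afer, F., Sullivan, T.~J. and Owhadi, H. (2021). Compression, inversion, and approximate PCA of dense kernel matrices at near-linear computational complexity. {\em Multiscale Model. Simul.} 19, 688--730.
\item Sibson, R. and Stone, G. (1991). Computation of thin-plate splines. {\em SIAM J. Sci. Statist. Comput.} 12, 1304--1313.
\item Tai, X.-C. (2003). Rate of convergence for some constraint decomposition methods for nonlinear variational inequalities. {\em Numer. Math.} 93, 755--786.
\item Vecchia, A.~V. (1988). Estimation and model identification for continuous spatial processes. {\em J. R. Stat. Soc. B} 50, 297--312.
\item Wahba, G. (1990). {\em Spline Models for Observational Data}. SIAM.
\item Wendland, H. (2005). {\em Scattered Data Approximation}. Cambridge University Press.
\item Wood, S.~N. (2003). Thin plate regression splines. {\em J. R. Stat. Soc. B} 65, 95--114.
\end{description}
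\end{small}
\end{document}
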